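# The Yang–Mills free energy beyond the leading term

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chatterjee determined the free energy of $U(N)$ lattice gauge theory at weak coupling up to an error $o(1)$. For every compact connected gauge group, we prove that in dimensions $d\ge4$ the infinite-volume free energy has an asymptotic expansion to all orders. In dimension three we expand it through order $\beta^{-3}$. As a consequence, the renormalized partition function on a torus of any fixed physical size converges as the lattice spacing tends to zero. The proof combines a small-field renormalization group with reflection positivity, which replaces the usual large-field expansion.

## 1. Introduction

Let $G$ be a closed connected subgroup of $U(N)$, of dimension $D\ge1$, with Lie algebra $\mathfrak g$. We write $|\cdot|$ for the Hilbert–Schmidt norm and $\operatorname{vol}G$ for the corresponding Riemannian volume. The Wilson action is
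$$S(U)=\sum_p\operatorname{Re}\operatorname{Tr}(1-U_p)=\tfrac12\sum_p|U_p-1|^2 .$$
Let $Z_n(\beta)=\int e^{-\beta S}dU$ be the partition function on the torus $(\mathbb Z/n\mathbb Z)^d$, with normalized Haar measure on each link. Let $Z(B_n,\beta)$ be the partition function on $B_n=\{0,\dots,n-1\}^d$ with free boundary conditions. Put
$$f_n(\beta)=n^{-d}\log Z_n(\beta),\qquad f=f_\infty=\lim_{n\to\infty}f_n,$$
$$\Psi_n(\beta)=n^{-d}\log Z(B_n,\beta)+\frac D2\Big(d-1-\frac dn+\frac1{n^d}\Big)\log\beta .$$
We assume $d\ge3$, since for $d=2$ the free energy is given by a single integral over $G$.

### Previous results

For $G=U(N)$, Chatterjee [1] proved that, as $n,\beta\to\infty$,
$$\Psi_n(\beta)\to\alpha_0:=(d-1)\log\frac{(2\pi)^{D/2}}{\operatorname{vol}G}+DK_d, \tag{1}$$
where $K_d$ depends only on $d$. Brennecke [2] showed that
$$K_d=-\frac{d-2}2\int_{[0,1]^d}\log\sum_{\mu=1}^d2(1-\cos2\pi x_\mu)\,dx .$$
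To my knowledge these are the most precise explicit asymptotics proved for non-abelian groups; see also the recent overview in [3].

Bałaban proved ultraviolet stability in three [4] and four [5] dimensions. His results are upper and lower bounds, uniform in the lattice spacing, after subtraction of counterterms generated by his renormalization group. In $d=3$, bounds of this kind locate $f_n$ to within $O(\beta^{-3})$ of the counterterms. They do not give convergence of the renormalized partition function.

Expansions to all orders are known for the plane rotator [6] and for $O(N)$ spin models in $d\ge3$ [7]. For gauge theories, the formal series has been computed to high order in $d=4$ [8]. In $d=3$, the form of Theorem B below is predicted in the physics literature [9, (2.3), (2.10)].

### New results

In what follows, $\alpha_0$ is the constant in (1).

**Theorem A.** Let $d\ge4$. There are real numbers $\alpha_1,\alpha_2,\dots$ such that for every $K$, as $\beta\to\infty$,
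$$f(\beta)=-\frac{(d-1)D}2\log\beta+\sum_{k=0}^K\alpha_k\beta^{-k}+O(\beta^{-K-1}).$$
Both one-sided derivatives of $f$ have the termwise differentiated expansion.

**Theorem B.** Let $d=3$. There are real numbers $\alpha_1,\alpha_2,\alpha_3$ and a continuous nonincreasing function $\mathcal R:(0,\infty]\to\mathbb R$ with the following property. If $\beta\to\infty$ and $n/\beta\to\lambda\in(0,\infty]$, where $n=\infty$ is allowed, then
$$f_n(\beta)=-D\log\beta+\alpha_0+\frac{\alpha_1}\beta+\frac{\alpha_2}{\beta^2}+\frac{\alpha_3\log\beta+\mathcal R(\lambda)}{\beta^3}+o(\beta^{-3}).$$

For a torus of physical side $L=n\epsilon$ and coupling $g$, we have $\beta=1/(g^2\epsilon)$. Theorem B then says that, as $\epsilon\to0$,
$$\log Z=L^3\Big[\frac{D\log(g^2\epsilon)+\alpha_0}{\epsilon^3}+\frac{\alpha_1g^2}{\epsilon^2}+\frac{\alpha_2g^4}{\epsilon}-\alpha_3g^6\log(g^2\epsilon)+g^6\mathcal R(g^2L)\Big]+o(1).$$
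The corresponding formula in [1] has error $o(\epsilon^{-3})$, and the problem of finding the exact asymptotics of the partition function is raised there.

The next theorem transfers the infinite-volume expansions to the boxes used in [1]. Together with Theorems A and B, it contains (1) for every $G$.

**Theorem C.** Uniformly in $n\ge2$ and $\beta\ge2$,
$$\Psi_n(\beta)=f(\beta)+\frac{(d-1)D}2\log\beta+O\Big(\frac{\log n}n\Big).$$

The coefficients $\alpha_k$, $k\ge1$, are obtained as convergent sums or limits of Gaussian integrals. We do not evaluate them in closed form, and we make no claim about a mass gap.

### Method

The block averages, the block axial gauge and the expansion around a constrained minimizer follow Bałaban [4, 10]. Convergence rates for block-spin kernels go back to King [11]. Generating asymptotic series by repeated integration by parts follows [6].

The main new step is the treatment of large fields in Section 6. Reflection positivity bounds the probability of a large field at scale $\ell$, in a torus of arbitrary size, using only a torus slightly larger than $\ell$. In that small torus, large fields at finer scales are absent with high probability, by induction. So we only ever integrate over configurations that are small everywhere, and no cluster expansion is needed.

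## 2. Reflection positivity

For an event $B$ on the torus, write $Z_n[B]=\int_Be^{-\beta S}dU$ and $\mathbb P_n(B)=Z_n[B]/Z_n$.

**Lemma 1.**

(a) The sequence $(f_n)_{n\ge2}$ is nonincreasing and converges. For $4\le2m\le n\le n'\le\infty$,
$$0\le f_n-f_{n'}\le2dm\,(1/n-1/n')\,(f_m-f).$$

(b) $n^df\le\log Z(B_n,\beta)\le(n-1)^df$.

(c) Let $L$ be even and divide $n$. If $B$ depends only on the links in $[0,L/2]^d$, then
$$\mathbb P_n(B)^{2^d}\le Z_L[B]\,e^{-L^df_n}.$$

*Proof.* (a) On a rectangular torus with sides $n_1,\dots,n_d$ we have $Z=\operatorname{Tr}T^{n_1}$, where $T$ is the transfer operator in direction 1. It has the form $T=e^{-\beta s/2}\,\mathsf K\Pi\,e^{-\beta s/2}$. Here $s\ge0$ is the action of one slice, $\mathsf K$ has the positive definite kernel $\prod_ee^{-\beta|u_e-u'_e|^2/2}$, and $\Pi$ projects onto gauge-invariant functions and commutes with $\mathsf K$. Thus $T\ge0$, as in [12].

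It follows that $n_1^{-1}\log Z$ is the logarithm of the $l^{n_1}$ norm of the eigenvalue sequence of $T$. It is therefore nonincreasing in $n_1$ and, by Hölder's inequality, convex in $1/n_1$. The same holds in each direction. The free energy per site is bounded below, so it converges, and it lies in $[f,f_m]$ when all sides are at least $m$. By convexity, increasing one side from $n$ to $n'$ lowers it by at most
$$\frac{1/n-1/n'}{1/m-1/n'}(f_m-f).$$
Summing over the $d$ directions proves (a).

(b) For the first inequality, tile a large torus by copies of $B_n$ and drop all other plaquettes. For the second, free boundary conditions in direction 1 give $\langle v,T^{n-1}v\rangle$, where $v=e^{-\beta s/2}$ has norm at most 1. This is at most $(\operatorname{Tr}T^{n'})^{(n-1)/n'}$. Repeat in each direction and let $n'\to\infty$.

(c) The measure is reflection positive across planes of sites, because the two halves are conditionally independent and identically distributed given the links in the reflecting planes. Let $B^*$ be the event that the reflected copy of $B$ occurs in every cube of the tiling of side $L/2$. The chessboard estimate [13] gives
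$$\mathbb P_n(B)\le\mathbb P_n(B^*)^{(L/2n)^d}.$$
In direction 1 we can write $Z_n[B^*]=\operatorname{Tr}(AA^*)^{n/L}$, where $A$ is the transfer kernel of a slab of width $L/2$ with the indicators inserted. Apply $\operatorname{Tr}(AA^*)^{n/L}\le(\operatorname{Tr}AA^*)^{n/L}$ in each direction in turn. This gives $Z_n[B^*]\le Z_L[B^*]^{(n/L)^d}\le Z_L[B]^{(n/L)^d}$, and (c) follows. ∎

## 3. Gaussian block averaging

In this section forms on $\mathbb Z^d$ are real, and constants depend only on $d$. Later we apply everything componentwise to $\mathfrak g$-valued forms. Let $\mathsf d$ be the lattice exterior derivative, and let $\tau_x\omega=\omega(x+\cdot)$. For a form with components $\omega_I$, $I\subset\{1,\dots,d\}$, define
$$(Q_\ell\omega)_I(y)=\ell^{-d}\sum_{x\in[0,\ell)^d}\ \sum_{u\in[0,\ell)^I}\omega_I(\ell y+x+u),$$
with sums over integer points. Then $\mathsf dQ_\ell=Q_\ell\mathsf d$ and $Q_mQ_\ell=Q_{\ell m}$.

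**Lemma 2.** For each square-summable 1-form $B$, some square-summable $A$ minimizes $\|\mathsf dA\|_2$ subject to $Q_\ell A=B$. Its curvature $F_\ell B:=\mathsf dA$ is unique, and
$$F_\ell B(x)=\ell^{-2}\sum_y\Phi_\ell(x/\ell-y)B(y),\qquad|\Phi_\ell(\xi)|\le Ce^{-c|\xi|}.$$
There is a function $\Phi_\infty$ on $\mathbb R^d$ such that $|\Phi_\ell(\xi)-\Phi_\infty(\xi')|\le C\ell^{-1/8}e^{-c|\xi|}$ whenever $\xi\in\ell^{-1}\mathbb Z^d$ and $|\xi-\xi'|_\infty\le2/\ell$.

*Proof.* Uniqueness follows from strict convexity. By Fourier transformation it suffices to treat data $Be^{ik\cdot y}$; we allow all $k\in[-4,4]^d$. Write
$$A(x)=\ell^{-1}\sum_mA_me^{ip\cdot x/\ell},\qquad p=k+2\pi m,\quad m\in\mathbb Z^d\cap(-\ell/2,\ell/2]^d .$$
Put
$$\delta_{m,\mu}=\ell(e^{ip_\mu/\ell}-1),\qquad\lambda_m=\delta_m^*\delta_m,\qquad u_{m,\mu}=\ell^{-1}\sum_{r=0}^{\ell-1}e^{irp_\mu/\ell},$$
and let $\mathsf Q_m=(\prod_\mu u_{m,\mu})\operatorname{diag}(u_{m,\mu})$. The problem is to minimize $\sum_mA_m^*(\lambda_m-\delta_m\delta_m^*)A_m$ subject to $\sum_m\mathsf Q_mA_m=B$.

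We have $u_{m,\mu}\delta_{m,\mu}=e^{ik_\mu}-1$. Uniformly in $\ell$,
$$|\delta_m|\le C(1+|m|),\quad|\lambda_m|\ge c|m|^2,\quad|\mathsf Q_m|\le C\prod_\mu(1+|m_\mu|)^{-1},\quad|\mathsf Q_0^{-1}|\le C. \tag{2}$$
Define the bounded positive semidefinite matrices
$$\mathsf L=(\mathsf Q_0^{-1})^*(\lambda_0-\delta_0\delta_0^*)\mathsf Q_0^{-1},\qquad\mathsf W=\sum_{m\ne0}\lambda_m^{-1}\mathsf Q_m\mathsf Q_m^* .$$
Then $\det(1+\mathsf W\mathsf L)\ge1$. Set
$$X=(1+\mathsf W\mathsf L)^{-1}B,\qquad A_0=\mathsf Q_0^{-1}X,\qquad A_m=\lambda_m^{-1}\mathsf Q_m^*\mathsf LX\quad(m\neq0).$$
The constraint holds. Each $\mathsf Q_m\delta_m$ is a multiple of $\mathsf Q_0\delta_0$, so $\mathsf L\mathsf Q_m\delta_m=0$. Therefore $(\lambda_m-\delta_m\delta_m^*)A_m=\mathsf Q_m^*\mathsf LX$ for every $m$. These are the Lagrange equations, so we have found a minimizer.

Define $\varphi_m(k)$ by $\varphi_m(k)B=\delta_m\wedge A_m$. Then
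$$\Phi_\ell(\xi)=\int_{[-\pi,\pi]^d}\sum_me^{ip\cdot\xi}\varphi_m(k)\frac{dk}{(2\pi)^d},\qquad|\varphi_m|\le C\eta_m,$$
where $\eta_m=(1+|m|)^{-1}\prod_\mu(1+|m_\mu|)^{-1}$. Note that $\sum_m(1+|m|)^{1/2}\eta_m<\infty$.

Continue all matrices, including the adjoints, holomorphically in $k$. Since $|\nabla_k\delta_m|\le C$ and $|\nabla_k\lambda_m|\le C(1+|m|)$, the bounds (2) persist in a strip of width independent of $\ell$. By Cauchy's estimates, $|\det(1+\mathsf W\mathsf L)|\ge1/2$ in a smaller such strip. The integrand is $2\pi$-periodic in $k$, by uniqueness of the minimizing curvature. Shifting the contour gives the exponential bound.

Define $\varphi_m^\infty$ and $\Phi_\infty$ by the same formulas with $\delta_m=ip$, $u_{m,\mu}=\int_0^1e^{irp_\mu}dr$ and $m\in\mathbb Z^d$. For large $\ell$ and $|m|\le\sqrt\ell$, the quantities $\delta_{m,\mu}$ and $u_{m,\mu}$ equal their limits up to factors $1+O(\ell^{-1/2})$. The remaining $m$ contribute $O(\ell^{-1/4})$. Hence $\sum_m|\varphi_m-\varphi_m^\infty|\le C\ell^{-1/4}$. Also $\Phi_\infty$ is Hölder continuous with exponent $1/2$. Thus $|\Phi_\ell(\xi)-\Phi_\infty(\xi')|\le C\ell^{-1/4}$, and $\Phi_\infty$ inherits the exponential bound. The geometric mean of the two bounds gives the last claim. ∎

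We record three consequences.

First, $F_\ell$ annihilates gradients. Indeed $\mathsf d\lambda=Q_\ell\mathsf d\tilde\lambda$, where $\tilde\lambda$ is the blockwise constant extension of $\lambda$.

Second, let $H_{\ell,m}B=Q_\ell A$, where $A$ is a minimizer for the constraint $Q_{\ell m}A=B$. This is defined up to a gradient. Minimizing in two stages shows that $H_{\ell,m}B$ minimizes $\|F_\ell A'\|_2$ subject to $Q_mA'=B$, and that
$$F_\ell H_{\ell,m}=F_{\ell m},\qquad\mathsf dH_{\ell,m}=Q_\ell F_{\ell m},\qquad\mathsf dH_{\ell,m}H_{\ell m,m'}=\mathsf dH_{\ell,mm'}. \tag{3}$$
On 2-forms, $\ell^{-2}Q_\ell$ is an average. Comparing its Riemann sums with integrals of $\Phi_\infty$, we get, uniformly in $m$,
$$\begin{gathered}\mathsf dH_{\ell,m}B(x)=m^{-2}\sum_y\Phi_{\ell,m}(x/m-y)B(y),\\|\Phi_{\ell,m}(\xi)|+\ell^{1/8}|\Phi_{\ell,m}(\xi)-\Phi_{\ell',m}(\xi)|\le Ce^{-c|\xi|}\qquad(\ell'\ge\ell).\end{gathered} \tag{4}$$

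Third, define the energy density
$$q_\ell(B)=\tfrac12\ell^{4-d}\sum_{x\in[0,\ell)^d}|F_\ell B(x)|^2 .$$
Its coefficients decay exponentially, uniformly in $\ell$, and converge at rate $\ell^{-1/8}$ in an exponentially weighted norm. By (3), and by Jensen's inequality applied to $\mathsf dB=Q_\ell F_\ell B$,
$$\sum_{x\in[0,m)^d}q_\ell(\tau_xH_{\ell,m}B)=m^{d-4}q_{\ell m}(B),\qquad|\mathsf dB(0)|^2\le2\sum_{y\in\{0,1\}^d}q_\ell(\tau_yB). \tag{5}$$

## 4. Local expansions

### 4.1 Scales

Fix an integer $K\ge1$, with $K=1$ if $d=3$. Put $w_*=16+4dK$ and $\kappa=1/(50d)$. Fix an integer $M\ge4^{40dK}$ that is also sufficiently large in terms of $d$. For $j\ge0$ let
$$\ell_j=M^j,\qquad g_j^2=\ell_j^{4-d}/\beta,\qquad\gamma_j=\max(g_0,g_j),\qquad t_j=\gamma_j^{-1/10}.$$
Thus $\gamma_j=g_j$ if $d=3$, and $\gamma_j=\beta^{-1/2}$ if $d\ge4$.

Call $j$ *admissible* if $\gamma_j\le\gamma_*$ and, when $d\ge4$, also $\ell_j\le\beta^K$. Here $\gamma_*$ is a sufficiently small constant. If $j$ is admissible, so is every $i<j$. From now on, constants may depend on $G,d,K,M$, but not on $\beta$, the admissible scale, the torus or the configuration. We often drop the subscript from $g_j,\gamma_j,t_j$.

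### 4.2 Regular polynomials

A *field* $v=(v_i)$ is a family of real numbers. Each index has a position in $\mathbb Z^d$, or in a fixed power of $\mathbb Z^d$, with boundedly many indices per position. Let $\langle i\rangle$ be $2$ plus the norm of the position. For a polynomial $p=\sum c_{i_1\dots i_r}v_{i_1}\cdots v_{i_r}$ of finite degree, possibly with infinitely many monomials, put
$$\|p\|_s=\sum|c_{i_1\dots i_r}|\,\langle i_1\rangle^s\cdots\langle i_r\rangle^s .$$

A *regular map* is a family $(p_i^{(j)})$ of polynomials of bounded degree, defined for all scales $j\ge0$ and independent of $\beta$, such that for every $s$ there is $C$ with
$$\begin{aligned}\|p_i^{(j)}\|_s&\le C\langle i\rangle^C(1+j)^C&&\text{if }d\ge4,\\\|p_i^{(j)}\|_s+e^{j/C}\|p_i^{(j+1)}-p_i^{(j)}\|_s&\le C\langle i\rangle^C&&\text{if }d=3.\end{aligned}$$
If there is a single output index we speak of a *regular polynomial*, or of a *regular number* if its degree is zero. For example, $q_{\ell_j}$ and $g_j/\gamma_j$ are regular.

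Write $X=O^*(\delta)$ if $|X_i|\le C\langle i\rangle^C(\log1/\gamma)^C\delta$ for all $i$. Call $X$ *negligible* if $X=O^*(\gamma^m)$ for every $m$.

Let $v=O^*(t)$. We say that $X$ has an *expansion of order $k$ in $v$* if, for every $m$,
$$X=\sum_{w=0}^m\gamma^wX_w(v)+O^*\big(t^k(\gamma t)^{m+1}\big).$$
Here the $X_w$ are regular maps whose monomials have degrees in $\{w+k,w+k-2,\dots\}$. We use four rules.

**(R1)** Sums, products and compositions of regular maps are regular. Indeed, $\|\cdot\|_s$ is submultiplicative. If $\|\psi_i\|_s\le C\langle i\rangle^{s'}$ with $C\ge1$, then $\|p\circ\psi\|_s\le C^{\deg p}\|p\|_{s'}$. Differences between consecutive scales are bounded by telescoping.

**(R2)** We have $\sum_i\langle i\rangle^s\|\partial_ip\|_s\le(\deg p)\|p\|_s$. So the derivatives of a regular polynomial may be summed against anything that grows polynomially in $i$.

**(R3)** Let $p$ be a regular map of degree $r$, let $v,v'=O^*(t)$, and let $v-v'=O^*(\delta)$. Then $p(v)=O^*(t^r)$ and $p(v)-p(v')=O^*(\delta t^{r-1})$. For $d\ge4$ this uses $j\le C\log(1/\gamma)$. Hence expansions can be multiplied, and their orders add. Substituting an expansion of order 1 into one of order $k$ gives an expansion of order $k$. The coefficients are computed as for formal power series.

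**(R4)** Let $\operatorname{Log}:G\to\mathfrak g$ be $\log U$ times a smooth cutoff function of $|U-1|^2$. We choose it to equal $\log$ near $1$ and to satisfy $|\operatorname{Log}U|\le2|U-1|$. For $X_i=O^*(t)$ in $\mathfrak g$, the quantities
$$g^{-1}\operatorname{Log}(e^{gX_1}\cdots e^{gX_r})\qquad\text{and}\qquad\operatorname{Ad}(e^{gX_1}\cdots e^{gX_r})$$
have expansions of orders 1 and 0, with leading terms $\sum X_i$ and the identity. The number and positions of the factors may grow polynomially with the output index. This is Taylor's theorem in $g$: the $m$-th derivative of the product is $O((\sum|X_i|)^m)$ for all real $g$, and $\operatorname{Log}$ is smooth on all of $G$.

### 4.3 Invariance

The group $G$ has an automorphism that inverts a maximal torus. To see this, write $G$ as a finite central quotient of the product of a torus and a simply connected group, and take inversion times the Chevalley involution. This automorphism sends each element to a conjugate of its inverse. It therefore preserves $\operatorname{Re}\operatorname{Tr}$ and the inner product on $\mathfrak g$.

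Call a polynomial in $\mathfrak g$-valued variables *invariant* if it is unchanged when this automorphism, or any inner automorphism, acts on all variables simultaneously. No nonzero element of $\mathfrak g$ is fixed by all these automorphisms. Hence **an invariant polynomial has no linear term**. All operations below commute with these automorphisms.

### 4.4 Effective actions

We extend torus configurations periodically to $\mathbb Z^d$. Let $\pi_x$ be the path from $0$ to $x$ that moves first in direction 1, then in direction 2, and so on. For an edge $e=(x,x')$, let $U^y_e$ be the holonomy around the loop $\pi_x\,e\,\pi_{x'}^{-1}$ translated by $y$. This is $U$ in the axial gauge about $y$. At scale $j$ put
$$a^y(U)=g_j^{-1}\operatorname{Log}U^y .$$
A gauge transformation $u$ acts on $a^y$ by $\operatorname{Ad}(u_y)$. The components of $\mathsf da^y(0)$ are exactly $g_j^{-1}\operatorname{Log}U_p$ for the plaquettes $p$ based at $y$.

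For a 1-form $A$, let $(\mathsf aA)_e$ be its circulation around the same loop. Then $\mathsf aA-A$ is a gradient. The loop bounds a ladder of at most $|x|_1$ plaquettes. So $(\mathsf aA)_e$ is a signed sum of at most $|x|_1$ values of $\mathsf dA$, and
$$|U^y_e-1|\le|x|_1\max_p|U_p-1|. \tag{6}$$

Define the small-field sets
$$\mathcal G_j(r)=\{U:|U_p-1|\le g_jr\text{ for all }p\}.$$
On $\mathcal G_j(Ct)$, (6) gives $|a^y_e|\le C't\langle e\rangle$. Also $U_e^y=\exp(ga^y_e)+O^*((gt)^m)$ for every $m$, because $|U-\exp\operatorname{Log}U|\le C_m|U-1|^m$. This error stays negligible after division by $g$. By (R4), the field $(a^{y+x}_e)_{x,e}$, computed in the axial gauge about $y$, therefore has an expansion of order 1 in $a^y$. Its leading term is $\mathsf a\tau_xa^y$.

An *interaction* is a family $P=(P_w)_{1\le w\le w_*}$ of invariant regular polynomials in a $\mathfrak g$-valued 1-form. The monomials of $P_w$ are required to have degrees in $\{w+2,w,\dots\}$ that are at least 2. The associated gauge-invariant action is
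$$S_j^P(U)=\sum_x\Big[q_{\ell_j}(a^x)+\sum_{w=1}^{w_*}\gamma_j^wP_w^{(j)}(a^x)\Big].$$

**Lemma 3.** Fix $C_1$. On a torus of side $n$, every $U\in\mathcal G_j(C_1t)$ satisfies
$$S_j^P(U)\ge c\,g^{-2}\sum_p|U_p-1|^2-Cn^d .$$
Moreover $\int_{\mathcal G_j(t)}e^{-S_j^P}dU\ge\exp(-Cn^d\log(1/\gamma))$.

*Proof.* The terms with $w\ge1$ contribute $O^*(\gamma t^3)=o(1)$ per site. By gauge invariance, $q_{\ell_j}(a^{x+y})=q_{\ell_j}(\tau_ya^x)+O^*(\gamma t^3)$ for $y\in\{0,1\}^d$. The first claim now follows from the inequality in (5).

If every link is within $g$ of $1$, then $U\in\mathcal G_j(4)$ and $S_j^P(U)\le Cn^d$. This set has Haar measure at least $(cg^D)^{dn^d}$, and $\log(1/g)\le C\log(1/\gamma)$. ∎

## 5. The small-field renormalization group

### 5.1 The block map

Let $\square_y=My+[0,M)^d$, with root $My$ and the spanning tree formed by the paths $My+\pi_x$. Let $W_{y,\mu}$ be the holonomy along the straight segment from $My$ to $M(y+e_\mu)$. Call a positively oriented edge starting in $\square_y$ *free* if it lies neither in the tree nor in one of these segments. Each block has $\nu=(d-1)(M^d-1)$ free edges.

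Apply the gauge transformation that equals $1$ at the roots and makes all tree links equal to $1$. Write $U_e=Y_e$ for a free edge inside $\square_y$, and $U_e=Y_eW_{y,\mu}$ for a free edge leaving $\square_y$ in direction $\mu$. Each $Y_e$ is the holonomy of a contractible loop of bounded length based at the root. Put $z_y=(\operatorname{Log}Y_e)_e\in\mathfrak g^\nu$.

A 1-form $A$ that vanishes on the trees has analogous additive coordinates $(W,z)$. Each path in the definition of $Q_M$ crosses exactly one block boundary. So there are fixed linear maps $\chi_\mu,\chi'_\mu$ such that
$$(Q_MA)_\mu(y)=\chi_\mu(z_y)+W_{y,\mu}+\chi'_\mu(z_{y+e_\mu}).$$
Define the coarse configuration $V=\mathcal BU$ by
$$V_{y,\mu}=e^{\chi_\mu(z_y)}\,W_{y,\mu}\,e^{\chi'_\mu(z_{y+e_\mu})}.$$
This map is defined for every $U$ and is gauge covariant. The link $V_{y,\mu}$ depends only on the links with both ends in $\square_y\cup\square_{y+e_\mu}$. By invariance of Haar measure, the image of $dU$ under $U\mapsto(Y,V)$ is the product Haar measure $dY\,dV$.

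For $i<j$ and $m=M^{j-i}$, define an operator on polynomials by
$$(T_{i,j}p)(B)=m^{-d}\sum_{x\in[0,m)^d}p\big(m^2\,\mathsf a\tau_xH_{\ell_i,m}B\big),$$
and let $T_{j,j}$ be the identity. Let $P_{w,r}$ be the part of $P_w$ of degree $r$. We order these components by increasing $w$, and for equal $w$ by decreasing $r$.

### 5.2 One step

**Proposition 4.** For every interaction $P$ there are an interaction $P'$ and regular numbers $\varepsilon_{j,k}$, $0\le k\le w_*/2$, with the following properties.

(a) Put
$$\varepsilon_j=\nu D\log g_j+\sum_k\varepsilon_{j,k}\gamma_j^{2k}.$$
Let $j+1$ be admissible, and let the fine torus have side $n=Mn'\ge\gamma_j^{-\kappa}$. There are constants $C,C_1$ such that, for every measurable $\phi\ge0$,
$$\int_{\mathcal G_j(t_j)}\phi(\mathcal BU)e^{-S_j^P}dU\le e^{n'^d\varepsilon_j+Cn^d\gamma_j^{w_*/2}}\int_{\mathcal G_{j+1}(C_1t_{j+1})}\phi\,e^{-S^{P'}_{j+1}}dV,$$
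$$\int_{\mathcal G_j(t_j)}e^{-S_j^P}dU\ge e^{n'^d\varepsilon_j-Cn^d\gamma_j^{w_*/2}}\int_{\mathcal G_{j+1}(t_{j+1})}e^{-S^{P'}_{j+1}}dV .$$

(b) $P'^{(j+1)}$ and $\varepsilon_{j,k}$ depend on $P$ only through $P^{(j)}$. Moreover
$$P'^{(j+1)}_{w,r}=\theta_{w,r}\,T_{j,j+1}P^{(j)}_{w,r}+\Xi^{(j+1)}_{w,r},\qquad\theta_{w,r}=(\gamma_j/\gamma_{j+1})^wM^{d-rd/2},$$
where $\Xi_{w,r}$ depends only on the components of $P$ that precede $(w,r)$.

(c) $\varepsilon_{j,0}-\nu\log\big((2\pi)^{D/2}/\operatorname{vol}G\big)$ equals $D$ times a number that does not depend on $G$.

*Proof.* **Step 1: fluctuation variables.** Let $HB$ be the representative of $H_{\ell_j,M}B$ that vanishes on the trees and satisfies $Q_MHB=B$. It is obtained by adding the gradient of a function with zero block averages. The coordinate $z_0(A)$ is a finite linear combination of values of $\mathsf dA$. So by (4),
$$\mathcal ZB:=M^{(4-d)/2}z_0(HB)$$
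is regular, annihilates gradients, and has uniformly exponentially decaying coefficients.

For $\zeta:\mathbb Z^d\to\mathfrak g^\nu$, let $E\zeta$ be the 1-form that vanishes on the trees, has coordinates $z=\zeta$, and satisfies $Q_ME\zeta=0$. Define a symmetric convolution operator $\Gamma$ by
$$\tfrac12\langle\zeta,\Gamma\zeta\rangle=\sum_xq_{\ell_j}(\tau_xE\zeta).$$
Since $\|\zeta\|_2\le C\|\mathsf dE\zeta\|_2$, (5) gives $\Gamma\ge c$. The kernel of $\Gamma$ decays exponentially, uniformly in $j$, and converges geometrically in $j$. Put $\Gamma_\sigma=1-\sigma+\sigma\Gamma$ for $\sigma\in[0,1]$. Inverting the smooth Fourier symbol shows that the kernel of $\Gamma_\sigma^{-1}$ is bounded, and converges geometrically in $j$, in every polynomially weighted norm. This holds uniformly in $\sigma$.

For fixed $V$, and $Y$ near the identity, change variables by
$$z_y=g_j\big(\mathcal Za^y(V)+\zeta_y\big),$$
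where $a^y(V)$ is taken at scale $j+1$. Define the transported fields
$$\zeta^y_x=\operatorname{Ad}\big(V(y+\pi_x)\big)\zeta_{y+x},\qquad v^y=(a^y(V),\zeta^y).$$

If $U\in\mathcal G_j(t)$, then the $Y_e$ and the plaquettes of $W$ are within $Cgt$ of $1$. Hence, for suitable constants $C_1,C_2$,
$$U\in\mathcal G_j(t)\ \Longrightarrow\ V\in\mathcal G_{j+1}(C_1t_{j+1})\ \text{ and }\ \max_y|\zeta_y|\le C_2t. \tag{7}$$

For the rest of the proof, $(V,\zeta)$ satisfies the right side of (7). Each link of $U$ is a bounded product of exponentials of linear functions of $z$ and at most one link of $V$. Pass to the axial gauge of $V$ about $y$ and apply Section 4.4, (R3) and (R4). For $x\in\square_0$, this shows that $a^{My+x}(U)$ has an expansion of order 1 in $v^y=(a,\zeta)$. Since $g_{j+1}/g_j=M^{(4-d)/2}$, its leading term is $\mathsf a\tau_xA$, where
$$A=M^{(4-d)/2}Ha+E\zeta. \tag{8}$$

The plaquettes of $U$ are within $Cgt$ of $1$. If $V\in\mathcal G_{j+1}(t_{j+1})$, then (4), (6), (8) and $t_{j+1}\le t$ give the sharper bound
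$$g^{-1}|U_p-1|\le C_0M^{-d/2}t+C\max_y|\zeta_y|+o(1),$$
where $C_0$ depends only on $d$. We require $M^{d/2}\ge2C_0$. Then
$$V\in\mathcal G_{j+1}(t_{j+1})\ \text{ and }\ \max_y|\zeta_y|\le t^{1/2}\ \Longrightarrow\ U\in\mathcal G_j(t). \tag{9}$$

**Step 2: the integrand.** Near the identity, $dY_e=(\operatorname{vol}G)^{-1}J(z_e)dz_e$, where $J$ is smooth and invariant and $J(0)=1$. Collect the terms of $S_j^P(U)-\sum_e\log J(z_e)$ that belong to $\square_y$. By (R3), their sum has an expansion $\sum_w\gamma^wh_w(v^y)$ of order 2, with invariant coefficients. Thus
$$e^{-S_j^P}dY=\Big(\frac{g^D}{\operatorname{vol}G}\Big)^{\nu n'^d}\exp\Big(-\sum_y\sum_{w=0}^{w_*}\gamma^wh_w(v^y)+O(n^d\gamma^{w_*/2})\Big)d\zeta. \tag{10}$$
With $A$ as in (8), we have $h_0=\sum_{x\in\square_0}q_{\ell_j}(\tau_xA)$ and, for $w\ge1$,
$$h_w=\sum_{x\in\square_0}P_w(\mathsf a\tau_xA)+\big(\text{terms not involving }P_{w'}\text{ for }w'\ge w\big). \tag{11}$$
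By (5), $h_0(a,0)=q_{\ell_{j+1}}(a)$. Since $Ha$ is a constrained minimizer and $Q_ME\zeta=0$, finitely supported fields satisfy
$$\sum_yh_0(\tau_ya,\tau_y\zeta)=\sum_yq_{\ell_{j+1}}(\tau_ya)+\tfrac12\langle\zeta,\Gamma\zeta\rangle. \tag{12}$$

We must integrate over $\{\max_y|\zeta_y|\le\varrho\}$, for $\varrho=t^{1/2}$ and for $\varrho=C_2t$. For $\sigma,\sigma'\in[0,1]$ put
$$h^{\sigma,\sigma'}=\tfrac{1-\sigma}2|\zeta_0|^2+\sigma h_0+\sigma'\sum_{w=1}^{w_*}\gamma^wh_w,\qquad\mathcal H=\sum_yh^{\sigma,\sigma'}(v^y).$$
Let $\mathbb E$ be expectation for the probability measure proportional to $e^{-\mathcal H}d\zeta$ on this domain. All estimates below are uniform in $\sigma$, $\sigma'$ and $V$.

Center the coordinates at an arbitrary site, called $0$, and let $\Omega$ be a fundamental cube of the coarse torus centered there. Use $(\zeta^0_x)_{x\in\Omega}$ as integration variables; this is an orthogonal change at each site. Call these variables $\zeta$, and extend them by zero outside $\Omega$. Outside $\Omega$ we have $\langle x\rangle\ge c\gamma^{-\kappa}$, so $\zeta^0-\zeta$ is negligible. Write $a=a^0(V)$.

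In the axial gauge about $0$, the gradient of $\mathcal H$ with respect to $\zeta_x$ is
$$\nabla_x\mathcal H=\sum_{y\in\mathbb Z^d}\operatorname{Ad}\big(V(y+\pi_{x-y})\big)^{-1}(\nabla_{x-y}h^{\sigma,\sigma'})(v^y).$$
By (R2)–(R4), this has an expansion of order 1 in $(a,\zeta)$. Its leading term is identified by (12), since $h_0$ is unchanged when a gradient is added to $a$. So for $x\in\Omega$ and every $m$,
$$\nabla_x\mathcal H=(\Gamma_\sigma\zeta)_x+\sum_{w=1}^m\gamma^wR_{w,x}(a,\zeta)+O^*\big(t(\gamma t)^{m+1}\big). \tag{13}$$
The regular map $R_w$ involves only $h_0,\dots,h_w$, and only $h_0$ when $\sigma'=0$.

**Step 3: boundary terms are negligible.** Let $\omega_x=e^{-\delta|x|}$ and $\rho=\sum_x\omega_x|\zeta_x|^2$. For a small fixed $\delta$, exponential decay gives $\|\omega^{1/2}\Gamma_\sigma\omega^{-1/2}-\Gamma_\sigma\|\le C\delta$. So (13) with $m=0$ yields
$$\sum_x\omega_x\langle\zeta_x,\nabla_x\mathcal H\rangle\ge c\rho-1 .$$

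Let $\mathfrak m_x$ be the integral of the normalized density over the face $\{|\zeta_x|=\varrho\}$ of the domain. Apply the divergence theorem to the vector field $(\rho^k\omega_x\zeta_x)_x$ times this density. The flux through every face is nonnegative, and $\rho\ge\varrho^2$ on the face $x=0$. Hence
$$\varrho^{2k+1}\mathfrak m_0\le\mathbb E\big[C_k\rho^k-c\rho^{k+1}\big]\le C'_k$$
for every $k$. Since $\varrho\ge t^{1/2}$ and the center was arbitrary, all $\mathfrak m_x$ are uniformly negligible.

**Step 4: expansion of expectations.** Let $p(a,\zeta)$ be a regular polynomial. Let $\langle p\rangle_\sigma$ be its expectation when $\zeta$ is the centered Gaussian field on $\mathbb Z^d$ with covariance $\Gamma_\sigma^{-1}$. There is a polynomial identity
$$p=\langle p\rangle_\sigma+\sum_x\big(\langle(\Gamma_\sigma\zeta)_x,X_x[p]\rangle-\nabla_x\cdot X_x[p]\big). \tag{14}$$
To construct $X$, set $X[p]=0$ if $p$ does not depend on $\zeta$. If $p$ is homogeneous of degree $k\ge1$ in $\zeta$, put $X'=k^{-1}\Gamma_\sigma^{-1}\nabla p$ and $X[p]=X'+X[\nabla\cdot X']$. Extend linearly. Euler's identity and induction on $k$ give (14), since the sum in (14) has Gaussian mean zero. By (R2), $\sum_x\langle x\rangle^s\|X_x[p]\|_s\le C_s\|p\|_s$.

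Define $\mathcal D_wp=\sum_x\langle R_{w,x},X_x[p]\rangle$. This operation preserves regularity and sends degree $r$ to degrees in $\{r+w,r+w-2,\dots\}$.

Now take $\mathbb E$ in (14), substitute (13), and integrate by parts. The terms with $x\notin\Omega$ are negligible by rapid decay. The boundary terms are negligible by Step 3. We obtain
$$\mathbb Ep=\langle p\rangle_\sigma-\sum_{w=1}^m\gamma^w\,\mathbb E[\mathcal D_wp]+O^*\big(t^{\deg p}(\gamma t)^{m+1}\big).$$
Iterating finitely many times gives $\mathbb Ep=\sum_{w=0}^m\gamma^w\mathbb E_w^{\sigma,\sigma'}p$ with an error of the same size. Here $\mathbb E_0^{\sigma,\sigma'}p=\langle p\rangle_\sigma$, and for $w\ge1$
$$\mathbb E^{\sigma,\sigma'}_wp=\sum_{k\ge1}\ \sum_{\substack{w_1+\dots+w_k=w\\w_i\ge1}}(-1)^k\langle\mathcal D_{w_k}\cdots\mathcal D_{w_1}p\rangle_\sigma .$$
These are regular polynomials in $a$. They do not depend on the torus, the center or $\varrho$.

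**Step 5: conclusion.** At $(\sigma,\sigma')=(0,0)$, the logarithm of $\int e^{-\mathcal H}d\zeta$ equals $\frac12\nu D\log2\pi$ per site, up to a negligible error. Integrate its derivative along the path $(0,0)\to(1,0)\to(1,1)$, using Step 4 at each site. At $(1,1)$ this gives
$$\log\int e^{-\mathcal H}d\zeta=\tfrac12\nu Dn'^d\log2\pi-\sum_y\sum_{w=0}^{w_*}\gamma^wI_w(a^y(V))+O(n^d\gamma^{w_*/2}), \tag{15}$$
where
$$I_w=\int_0^1\mathbb E_w^{\sigma,0}\big(h_0-\tfrac12|\zeta_0|^2\big)\,d\sigma+\sum_{w'=1}^w\int_0^1\mathbb E^{1,\sigma'}_{w-w'}h_{w'}\,d\sigma' .$$

Each $I_w$ is regular and invariant, with degrees in $\{w+2,w,\dots\}$. It therefore has no linear term, and no constant term when $w$ is odd. Also $I_0=q_{\ell_{j+1}}+I_0(0)$, and $I_0(0)$ is $D$ times a number independent of $G$. Set $P'^{(0)}=0$ and
$$P_w'^{(j+1)}=(\gamma_j/\gamma_{j+1})^w\big(I_w-I_w(0)\big),\qquad\varepsilon_{j,k}=-I_{2k}(0)+\mathbf 1_{k=0}\,\nu\log\frac{(2\pi)^{D/2}}{\operatorname{vol}G}.$$
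Then (c) holds, and (a) follows from (7), (9), (10) and (15).

For (b), note that for $w\ge1$ the polynomial $I_w-\langle h_w\rangle_1$ involves only $h_{w'}$ with $w'<w$. By (11), the component $P_{w,r}$ enters $\langle h_w\rangle_1$ only in degrees $r,r-2,\dots$. Its contribution in degree $r$ is obtained by setting $\zeta=0$, and equals $M^{d-rd/2}T_{j,j+1}P_{w,r}$. ∎

### 5.3 Iteration

Define $P_w^{(0)}$ by the Taylor series
$$\frac1{2g^2}\sum_{\mu<\mu'}\big|e^{g(\mathsf da)_{\mu\mu'}(0)}-1\big|^2=q_1(a)+\sum_{w\ge1}g^wP^{(0)}_w(a).$$
Define $P^{(j+1)}$ from $P^{(j)}$ recursively by the formulas of Proposition 4. At a single scale, these formulas only require that all norms $\|P_w^{(j)}\|_s$ be finite, and they preserve this property.

**Proposition 5.** The sequence $P$ so defined is an interaction.

*Proof.* Only regularity needs proof. For $i<j$, the polynomial $T_{i,j}p$ is unchanged when a gradient is added to its argument. Hence (3) gives $T_{j,k}T_{i,j}=T_{i,k}$.

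By (4), for $x\in[0,m)^d$ the linear functional $B\mapsto(m^2\mathsf a\tau_xH_{\ell_i,m}B)_e$ has $\|\cdot\|_s$ norm at most $C_s\langle e\rangle^{s+1}$. When $i$ increases by one with $m$ fixed, it changes by at most $C_s\ell_i^{-1/8}\langle e\rangle^{s+1}$. So for polynomials of bounded degree, uniformly in $i\le j$,
$$\|T_{i,j}p\|_s\le C_s\|p\|_{s+1},\qquad\|(T_{i+1,j+1}-T_{i,j})p\|_s\le C_s\ell_i^{-1/8}\|p\|_{s+1}. \tag{16}$$

We induct on the components $(w,r)$. Suppose that all earlier components are regular. Apply Proposition 4 to the interaction that consists of those components only. This shows that $\Xi=\Xi_{w,r}$ is regular. With $\Xi^{(0)}=P^{(0)}_{w,r}$ and $\theta=\theta_{w,r}$, we have
$$P^{(j)}_{w,r}=\sum_{i=0}^j\theta^{j-i}T_{i,j}\Xi^{(i)} .$$
If $d\ge4$, then $\theta\le1$ because $r\ge2$. So (16) gives polynomial growth in $j$.

If $d=3$, then $\theta\le M^{-1/2}$, so the sum is bounded in every norm. Moreover
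$$P^{(j+1)}_{w,r}-P^{(j)}_{w,r}=\theta^{j+1}T_{0,j+1}\Xi^{(0)}+\sum_{i=0}^j\theta^{j-i}\big(T_{i+1,j+1}\Xi^{(i+1)}-T_{i,j}\Xi^{(i)}\big).$$
By (16), this has norm at most $C\theta^j+C\sum_{i\le j}\theta^{j-i}e^{-i/C}$, which decays geometrically. ∎

From now on, $S_j=S_j^P$ for this interaction. On $\mathcal G_0(t_0)$ we have $\beta S=S_0+O(n^d\gamma_0^{w_*/2})$.

## 6. Large fields

Let $k_j$ be the least power of $M$ with $k_j\ge\gamma_j^{-\kappa}$, and put $L_j=2k_j\ell_j$. Since $\ell_j\gamma_j^{-\kappa}$ increases with $j$, the number $L_i$ divides $L_j$ for $i\le j$.

Let $j$ be admissible and let $L_j$ divide $n$. Put $n_j=n/\ell_j$ and $U^{(j)}=\mathcal B^jU$. Define
$$\mathcal E_j=\sum_{i<j}\ell_{i+1}^{-d}\varepsilon_i,\qquad Z_j^{\rm eff}(n_j)=\int_{\mathcal G_j(t_j)}e^{-S_j}dV,$$
where the integral is on the torus of side $n_j$. Let $\mathcal A_j$ be the event that $U^{(i)}\in\mathcal G_i(t_i)$ for all $i<j$.

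The accumulated error satisfies
$$\sum_{i\le j}n_i^d\gamma_i^{w_*/2}\le Cn_j^d\gamma_j^8 .$$
For $d=3$ this follows from $\gamma_i^2=\gamma_j^2\ell_i/\ell_j$. For $d\ge4$ it follows from $\ell_j^d\le\gamma^{-2dK}$. Iterating Proposition 4(a) therefore gives
$$Z_n\ge e^{n^d\mathcal E_j-Cn_j^d\gamma_j^8}\,Z^{\rm eff}_j(n_j) \tag{17}$$
and, for $j\ge1$ and every measurable set $B'$,
$$Z_n\big[\mathcal A_j\cap\{U^{(j)}\in B'\}\big]\le e^{n^d\mathcal E_j+Cn_j^d\gamma_j^8}\int_{B'\cap\mathcal G_j(C_1t_j)}e^{-S_j}dV. \tag{18}$$
By (17) and Lemma 3,
$$f_n\ge\mathcal E_j-C\ell_j^{-d}\log(1/\gamma_j). \tag{19}$$

Put $\Lambda_j=(\beta\ell_j^{-\vartheta})^{1/20}$, where $\vartheta=1$ if $d=3$ and $\vartheta=1/(2K)$ if $d\ge4$. By admissibility and the choice of $M$,
$$\gamma_j^{-1/20}\le\Lambda_j\le t_j,\qquad\Lambda_i\ge4^{d(j-i)}\Lambda_j\quad(i\le j).$$

**Proposition 6.** Let $j$ be admissible and let $L_j$ divide $n$. For every plaquette $p$ at scale $j$,
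$$\mathbb P_n\big(|U^{(j)}_p-1|>g_jt_j\big)\le e^{-\Lambda_j}.$$

*Proof.* Call this event $B$. After a translation, it depends only on the links in $[0,2\ell_j)^d\subset[0,L_j/2]^d$. We induct on $j$, and first show that
$$Z_{L_j}[B]\le\exp\big(L_j^d\mathcal E_j+Ck_j^d-4^d\Lambda_j\big). \tag{20}$$
For $j=0$ this holds because $Z_{L_0}[B]\le e^{-t_0^2/2}$.

Let $j\ge1$. For every multiple $n$ of $L_j$, the induction hypothesis and a union bound give
$$\mathbb P_n(\mathcal A_j^c)\le d^2n_j^d\sum_{m\ge1}M^{dm}e^{-4^{dm}\Lambda_j}\le Cn_j^de^{-4^d\Lambda_j}. \tag{21}$$
Take $n=L_j$. Then $n_j^d=(2k_j)^d\le C\gamma_j^{-1/50}$, so the right side of (21) is at most $1/2$. By (18) and Lemma 3,
$$Z_{L_j}\le2Z_{L_j}[\mathcal A_j]\le\exp\big(L_j^d\mathcal E_j+Ck_j^d\big) \tag{22}$$
and
$$Z_{L_j}[\mathcal A_j\cap B]\le\exp\big(L_j^d\mathcal E_j+Ck_j^d-ct_j^2\big).$$
Now add $Z_{L_j}[\mathcal A_j^c]$, which is bounded by (21) and (22). Since $ct_j^2\ge4^d\Lambda_j$, we obtain (20).

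Finally, let $n$ be any multiple of $L_j$. Lemma 1(c), (19) and (20) give
$$\mathbb P_n(B)^{2^d}\le\exp\big(Ck_j^d\log(1/\gamma_j)-4^d\Lambda_j\big)\le e^{-2^d\Lambda_j}.$$
The last step uses $k_j^d\le C\gamma_j^{-1/50}$ and $\Lambda_j\ge\gamma_j^{-1/20}$. No constant depends on $j$, so a single choice of $\gamma_*$ closes the induction. ∎

**Corollary 7.** Let $j\ge1$ be admissible. For all $n$ with $L_j\le n\le\infty$,
$$|f_n-\mathcal E_j|\le C\ell_j^{-d}\log(1/\gamma_j). \tag{23}$$
If $L_j$ divides $n$ and $n_j\le\gamma_j^{-5}$, then
$$f_n=\mathcal E_j+n^{-d}\log Z_j^{\rm eff}(n_j)+O(\ell_j^{-d}\gamma_j^8). \tag{24}$$

*Proof.* The bound (23) follows from (19), (22) and the monotonicity of $f_n$. Under the second hypothesis, (21) and Proposition 6 give $\mathbb P_n(\mathcal A_{j+1}^c)\le Cn_j^de^{-\Lambda_j}\le\gamma_j^8$. So (24) follows from (17) and from (18) with $B'=\mathcal G_j(t_j)$. ∎

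## 7. Proofs of the theorems

We have $\nu\sum_{i\ge0}\ell_{i+1}^{-d}=d-1$. Hence
$$\sum_{i\ge0}\ell_{i+1}^{-d}\big(\nu D\log g_i+\varepsilon_{i,0}\big)=-\frac{(d-1)D}2\log\beta+\alpha_0 \tag{25}$$
for some constant $\alpha_0$. By Proposition 4(c), this constant has the form (1), with a number independent of $G$ in place of $K_d$. Once the expansions below are proved, Lemma 1(b) and Chatterjee's theorem for $G=U(1)$ identify that number as $K_d$.

### Proof of Theorem A

Let $j$ be maximal with $\ell_j\le\beta^K$. It is admissible for large $\beta$. The numbers $\varepsilon_{i,k}$ grow at most polynomially in $i$, so the series
$$\alpha_k=\sum_{i\ge0}\ell_{i+1}^{-d}\varepsilon_{i,k}\qquad(1\le k\le w_*/2)$$
converge. Extending the sum that defines $\mathcal E_j$ to all $i\ge0$ changes it by $O(\beta^{-dK}(\log\beta)^C)$. Since $dK>K+1$, (23) and (25) give the expansion to order $K$. By uniqueness of asymptotic expansions, the coefficients do not depend on $K$ or $M$.

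The function $f$ is convex. Its one-sided derivatives at $\beta$ therefore lie between the backward and forward difference quotients with step $\beta^{-K}$. Evaluating these quotients with the expansion to order $2K$ gives the differentiated series with error $O(\beta^{-K-1})$. ∎

### Proof of Theorem B

Now $\gamma_i^2=g_i^2=\ell_i/\beta$, and $\varepsilon_{i,k}$ converges geometrically to a limit $\varepsilon_{\infty,k}$. Define
$$\alpha_k=M^{-3}\sum_{i\ge0}\ell_i^{k-3}\varepsilon_{i,k}\quad(k=1,2),\qquad\alpha_3=\frac{\varepsilon_{\infty,3}}{M^3\log M},$$
$$f^{\rm div}(\beta)=-D\log\beta+\alpha_0+\frac{\alpha_1}\beta+\frac{\alpha_2}{\beta^2}+\frac{\alpha_3\log\beta}{\beta^3},\qquad R(\beta,n)=\beta^3\big(f_n(\beta)-f^{\rm div}(\beta)\big).$$
We write $\beta=\ell_jb$, so that $\gamma_j=b^{-1/2}$. Then $k_j=k(b)\le Mb^{\kappa/2}$ depends only on $b$.

**Step 1: the vacuum terms converge.** By (25), $\beta^3(\mathcal E_j-f^{\rm div}(\beta))$ equals
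$$\begin{aligned}&-b^3\sum_{m\ge0}M^{-3(m+1)}\Big[\frac{\nu D}2\log\frac{M^m}b+\sum_{k=0}^2\varepsilon_{j+m,k}\Big(\frac{M^m}b\Big)^k\Big]\\&+M^{-3}\sum_{i<j}(\varepsilon_{i,3}-\varepsilon_{\infty,3})-\alpha_3\log b+M^{-3}\sum_{k=4}^{w_*/2}\sum_{m=1}^j\varepsilon_{j-m,k}\,(M^mb)^{3-k}.\end{aligned}$$
Each sum converges as $j\to\infty$, uniformly for $b$ in compact subsets of $(0,\infty)$.

**Step 2: dependence on the volume.** Fix $\lambda_0>0$. Choose $b_0\ge\gamma_*^{-2}$ so that $2k(b)\le\lambda_0b/3$ for all $b\ge b_0$. Given a large $\beta$, choose $j$ so that $b\in[b_0,Mb_0]$. Then $m=\lfloor\lambda_0\beta/2\rfloor\ge L_j$, and (23) gives $f_m-f\le C(\lambda_0)\beta^{-3}$. By Lemma 1(a),
$$|R(\beta,n)-R(\beta,n')|\le C(\lambda_0)\,|\beta/n-\beta/n'|\qquad(\lambda_0\beta\le n,n'\le\infty). \tag{26}$$

**Step 3: convergence along geometric sequences.** Fix $\lambda\in(0,\infty]$ and put $R_\lambda(\beta)=R(\beta,\lceil\lambda\beta\rceil)$. Let $n(b)$ be the least multiple of $2k(b)$ that is at least $b\min(\lambda,b)$. Then $b/n(b)\to1/\lambda$ as $b\to\infty$, and $n(b)\le b^{5/2}$ for large $b$. By (24) and (26),
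$$R_\lambda(\ell_jb)=\beta^3\big(\mathcal E_j-f^{\rm div}(\beta)\big)+\Big(\frac b{n(b)}\Big)^3\log Z_j^{\rm eff}(n(b))+o(1),$$
where $o(1)$ tends to zero as $b\to\infty$, uniformly in $j\ge1$.

Let $b_*$ be a large power of $M$, and let $b\in[b_*,Mb_*]$. In the integral $Z_j^{\rm eff}(n(b))$, the torus, the domain and the bounded functions $a^x$ depend on $b$ but not on $j$. The polynomials $q_{\ell_j}$ and $P_w^{(j)}$ converge in $\|\cdot\|_0$. Thus $S_j$ converges uniformly, and $\log Z_j^{\rm eff}(n(b))$ converges uniformly in $b\in[b_*,Mb_*]$. Together with Step 1, this shows that
$$\limsup_{j,j'\to\infty}\ \sup_{b\in[b_*,Mb_*]}\big|R_\lambda(M^jb)-R_\lambda(M^{j'}b)\big|$$
tends to zero as $b_*\to\infty$. But this quantity does not depend on the power $b_*$, so it equals zero.

Hence there is a function $\psi_M$ of period $\log M$ such that
$$R_\lambda(e^s)-\psi_M(s)\to0\qquad(s\to\infty).$$
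By (26), $R_\lambda$ is continuous apart from isolated jumps of size $O(1/\beta)$. So the uniform limit $\psi_M$ is continuous.

**Step 4: the periodic function is constant.** Taking $\lambda=\infty$ shows that $f-f^{\rm div}=O(\beta^{-3})$. This determines $\alpha_0,\dots,\alpha_3$, so $f^{\rm div}$ and $R_\lambda$ do not depend on $M$.

Run the whole argument with block factors $M$ and $M+1$. Then $\psi_M(s)-\psi_{M+1}(s)\to0$. So the periodic function $\psi_M(s+\log(M+1))-\psi_M(s)$ tends to zero, and hence vanishes identically. The numbers $\log M$ and $\log(M+1)$ are incommensurable and $\psi_M$ is continuous, so $\psi_M$ is a constant. Call it $\mathcal R(\lambda)$.

By (26), $R(\beta,n)\to\mathcal R(\lambda)$ whenever $n/\beta\to\lambda$, and $\mathcal R$ is continuous on $(0,\infty]$. It is nonincreasing by Lemma 1(a). ∎

### Proof of Theorem C

Let $\beta_n=\beta_0n^{10(d+1)}$, where $\beta_0$ is a large constant. For $2\le\beta\le\beta_n$, the claim follows from Lemma 1(b) and $|f|\le C\log\beta$. For $\beta\ge\beta_n$, Theorems A and B give $f+\frac12(d-1)D\log\beta=\alpha_0+O(1/n)$. It remains to show that $\Psi_n$ varies by $O(1/n)$ on $[\beta_n,\infty)$.

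Fix the axial gauge in $B_n$. This leaves $N_n=(d-1)n^d-dn^{d-1}+1$ links. As in [1], the ladder argument behind (6) and the Cauchy–Schwarz inequality give $|U_e-1|^2\le2dn\,S(U)$. In the same way, $|X_e|^2\le2dn\,S_2(X)$ for the quadratic action $S_2(X)=\frac12\|\mathsf dX\|_2^2$.

Consider the region where $U_e=e^{X_e}$ with $|X_e|\le\beta^{-2/5}$ for all $e$. There, $e^{-\beta S}dU$ equals $(\operatorname{vol}G)^{-N_n}e^{-\beta S_2}dX$ up to a factor $\exp O(n^d\beta^{-1/5})$.

Outside this region, both $\beta S$ and $\beta S_2$ are at least $c\beta^{1/5}/n\ge cn^d\beta^{1/10}$. So the complement carries a fraction at most $\exp(-c'n^d\beta^{1/10})$ of either integral. For the group integral this follows from $Z(B_n,\beta)\ge e^{n^df}\ge e^{-Cn^d\log\beta}$. For the Gaussian integral it follows from $\int e^{-\beta S_2/2}=2^{DN_n/2}\int e^{-\beta S_2}$.

The full Gaussian integral is proportional to $\beta^{-DN_n/2}$. Hence, for $\beta\ge\beta_n$, $\Psi_n(\beta)$ equals a constant depending on $n$, plus $O(\beta^{-1/5})$. Since $\beta_n^{-1/5}\le1/n$, this completes the proof. ∎
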